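\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vk}{\varkappa}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
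\newcommand{\cU}{\mathcal U}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sheared equilibria without islands]{Force-free MHD equilibria with magnetic shear\\ and no magnetic islands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all the magnetic islands of a sheared, nonsymmetric force-free field can be removed at once in a toroidal domain around its axis. The theorem applies to vacuum fields and to Beltrami fields of any eigenvalue, and to an open set of such fields with prescribed first jet along an arbitrary closed analytic curve. The correction is small, solves the same equation and vanishes to any given order on the curve. The corrected field is tangent to an analytic foliation by nested tori with strictly monotone rotational transform, so a dense family of rational surfaces survives intact. In particular, there are analytic MHD equilibria with nested flux surfaces and shear of every knot type. The proof is a Newton scheme in which the resonances are cancelled by solving an exponentially ill-posed control problem. The exponential loss is avoided by working in a complex domain that is adapted, at each step, to the characteristics of the Laplacian.
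\end{abstract}
\maketitle

\section{Introduction}

A magnetohydrodynamic (MHD) equilibrium in a toroidal domain $\Om\subset\RR^3$ consists of a magnetic field $B$, tangent to $\pd\Om$, and a pressure $P$ such that
\[
B\times\curl B+\nabla P=0\,,\qquad \Div B=0\,.
\]
The basic solutions are those of
\begin{equation}\label{ff}
\curl B=\la B\,,\qquad \Div B=0
\end{equation}
with $\la$ a real constant. For $\la=0$ these are the vacuum fields on which stellarators are based, and for $\la\ne0$ they are the Beltrami fields that describe relaxed plasmas. In both cases we say that $B$ is \emph{force-free with eigenvalue $\la$}.

To confine a plasma, the field lines should lie on nested tori. The mean number of poloidal turns per toroidal turn on such a torus is its \emph{rotational transform}, and the derivative of this number across the tori is the \emph{magnetic shear}. If there is shear, the tori with rational transform are dense. Without a continuous symmetry each of them is expected to break into a chain of islands, and this is one of the mechanisms behind Grad's conjecture~\cite{Grad} that nested equilibria must be symmetric; see the survey~\cite{Hel}.

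KAM theory avoids the rational tori. In this way Enciso and Peralta-Salas~\cite{Acta} found Beltrami fields with a positive measure set of invariant tori near any knot. Bruno and Laurence~\cite{BL}, near axial symmetry, and Enciso, Luque and Peralta-Salas~\cite{ELP}, for any knot type, glued force-free fields along such tori to obtain equilibria with stepped pressure. These results say nothing about the gaps between the tori. Cary~\cite{Cary} and Hanson and Cary~\cite{HC} proposed instead to remove the islands by adjusting the harmonics of a vacuum field. Their method treats finitely many resonances, and Sengupta and Weitzner~\cite{SW} gave formal expansions to all orders in a periodic slab. As far as we know, no procedure of this kind has been shown to converge.

Grad's conjecture has recently been disproved by G\'omez-Serrano, Liehr and Taylor~\cite{GLT} and by Landreman~\cite{Lan}, whose explicit solutions include a sheared family. Closed formulas for nonsymmetric vacuum fields with nested tori were then found by L\'opez~\cite{Lop} and by Sengupta et al.~\cite{Sen}, the latter with shear, and for force-free fields in~\cite{Sen2}. In these examples the geometry is dictated by the formula. For arbitrary knot types, Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP} construct smooth equilibria with nonconstant pressure and constant transform. With shear they obtain any finite regularity, and they point out that their argument does not reach $C^\infty$.

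This leaves open whether sheared fields without islands are accidents of special geometries, or whether the infinitely many resonances of a given field can really be removed. We prove that, for vacuum and Beltrami fields, they can.

\subsection{Integrable fields with shear}

We write $\TT:=\RR/2\pi\ZZ$, and $w=\sqrt\psi\,e^{i\te}$ for the points of a closed disk $\mathbb D\subset\CC$ centered at the origin.

\begin{definition}\label{D.int}
A field $B$ is \emph{integrable with shear} in a toroidal domain $\Om$, with \emph{axis} $\gamma$, if there is an analytic diffeomorphism $\mathbb D\times\TT\to\overline\Om$ that maps $\{0\}\times\TT$ onto $\gamma$ and transforms $B$ into a positive multiple of
\[
\pd_t+(\iota_0+b\psi)\,\pd_\te\,,
\]
where $\iota_0$ and $b\ne0$ are constants.
\end{definition}

Such a field has no zeros and is tangent to $\pd\Om$. The function $\psi$ is an analytic first integral, and a dense set of its level tori consist entirely of closed field lines.

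\subsection{Statement of the main results}

In what follows $\gamma\subset\RR^3$ is any embedded closed analytic curve and $\la$ is any real number. All force-free fields have eigenvalue~$\la$.

\begin{theorem}[Removal of all the islands]\label{T.heal}
Given an integer $\ell\ge2$ and $\de_*>0$, there are a tube $\mathcal T$ around $\gamma$, a complex neighborhood $\cU$ of $\overline{\mathcal T}$, a force-free field $B^0$ holomorphic in $\cU$, and $\eta_*>0$, with the following property. Let $B'$ be any real force-free field, holomorphic in $\cU$, such that
\[
\sup_{\cU}|B'-B^0|\le\eta_*\,,\qquad B'-B^0=O(\dist(\cdot,\gamma)^2)\,.
\]
Then there is a force-free field $\widehat B$ in $\mathcal T$ such that:
\begin{enumerate}
\item $|\widehat B|\le\de_*|B'|$ and $\widehat B=O(\dist(\cdot,\gamma)^\ell)$.
\item $B'+\widehat B$ is integrable with shear, with axis $\gamma$, in a toroidal domain $\Om\subset\mathcal T$ that contains a tube independent of $B'$.
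\end{enumerate}
\end{theorem}

Thus the integrable fields form an infinite-dimensional set, and near $B^0$ integrability puts no constraint on the Taylor coefficients of orders $2$ to $\ell-1$ along the axis. The construction also gives the following existence result.

\begin{theorem}[Sheared equilibria with prescribed axis]\label{T.main}
There are a toroidal domain $\Om$ with analytic boundary and a force-free field $B$ that is integrable with shear in $\Om$, with axis $\gamma$. The sign of the shear can be prescribed. Given $L>1$, one can also arrange that $B$ be force-free in the tube around $\gamma$ of radius $L\max_{x\in\overline\Om}\dist(x,\gamma)$.
\end{theorem}

\begin{remark}
The number $\iota_0$ will be irrational, so $\gamma$ is an isolated closed field line. Any Killing field that preserves $B$ is then tangent to $\gamma$. Hence $B$ has no continuous Euclidean symmetry unless $\gamma$ is a circle.
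\end{remark}

\begin{remark}
When $\la=0$, one can cut off a vector potential of $B$ near the boundary of the large tube. This exhibits $B$ as the field of a smooth, compactly supported current that stays many minor radii away from $\Om$.
\end{remark}

\begin{remark}
The domains we obtain are thin, and the total variation of the transform is small. The pressure is constant. A pressure gradient imposes a second condition on each rational torus, namely that $\oint dl/|B|$ be the same for all its field lines, and we do not treat that problem.
\end{remark}

\subsection{Strategy of the proof}

We start from a thin version of the classical stellarator with triangular cross sections~\cite{Mer}, which is approximately integrable and has shear. We correct both the field and the conjugacy by a Newton scheme~\cite{Zeh}. The linearized equation can be solved when the error has no resonant flux, which is one condition for each Fourier mode $(m,n)$ on the torus of transform $-n/m$. We meet these conditions by adding force-free fields.

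The difficulty is that this amounts to prescribing interior values of solutions to an elliptic equation. With the usual analytic norms, the correction of the mode $(m,n)$ exceeds the error by a factor $e^{cm}$. Each step then consumes a fixed amount of analyticity, and the scheme cannot be iterated.

We remove this loss by the choice of the complex domain. At each point there is a null covector orthogonal to the field. The shear allows us to reparametrize the complex field lines so that this covector becomes exactly the resonant one, $d\te-\iota\,dt$. In the new coordinates we attach to the domain a wedge whose edge is a totally real $3$-manifold. Resonant fluxes are best estimated on the edge. Since the null covector is real there, we can also construct force-free Gaussian beams that attain their maximum at any given point of the edge. Superpositions of these beams cancel all the resonant fluxes with a polynomial loss. The wedge depends on the solution, and we update it at each step.

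Gaussian beams are a standard tool~\cite{Ral}, and adapting exponential weights to a complex canonical transformation is an idea from analytic microlocal analysis~\cite{Sj}. The change of parameter is a complex analog of the integrated local shear~\cite{GC}.

\subsection{Organization of the paper}

In Section~\ref{S.tubes} we construct force-free fields in thin tubes. Section~\ref{S.proof} contains the proof of the main theorems, assuming two linear results. The first, on the cohomological equation, is proved in Section~\ref{S.cohom}. The second, on the control of the resonant fluxes, is proved in Section~\ref{S.control}. Appendix~\ref{A.goursat} solves the Goursat problem that produces the beams.

\section{Construction of force-free fields in thin tubes}\label{S.tubes}

\subsection{Coordinates}

After a dilation, we can assume that $\gamma$ is parametrized by arc length $t\in\TT$. Take an analytic periodic orthonormal normal frame $n_1,n_2$, with $n_1\times n_2=\gamma'$, such that $\varpi:=n_1'\cdot n_2$ is constant. By rotating the frame one can add any integer to $\varpi$, so we may assume that
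\[
\om:=\tfrac12\la-\varpi
\]
is nonzero and has a prescribed sign. For small $\ep>0$ we use the coordinates
\[
x=\gamma(t)+\ep(x_1n_1+x_2n_2)\,,\qquad z_1:=x_1+ix_2\,,\quad z_2:=x_1-ix_2\,,
\]
and regard $(z_1,z_2,t)\in\CC^2\times(\CC/2\pi\ZZ)$ as independent complex variables, with $\pd_j:=\pd_{z_j}$. A star denotes conjugation with respect to the involution $(z_1,z_2,t)\mapsto(\bar z_2,\bar z_1,\bar t\,)$. Objects fixed by it are called \emph{real}. From now on, the size of a field or form refers to its components in these coordinates.

Set $h:=1-\ep(x_1n_1+x_2n_2)\cdot\gamma''$ and $\cD:=\pd_t-i\varpi(z_1\pd_1-z_2\pd_2)$. The fields $\ep^{-1}\pd_{x_1}$, $\ep^{-1}\pd_{x_2}$, $h^{-1}\cD$ are orthonormal, and
\begin{equation}\label{lap}
\frac{\ep^2}4\Delta=\pd_1\pd_2+\frac{\pd_1h\,\pd_2+\pd_2h\,\pd_1}{2h}+\frac{\ep^2}4\,h^{-1}\cD\,h^{-1}\cD\,.
\end{equation}
We say that a covector $\xi=\xi_1dz_1+\xi_2dz_2+\xi_3dt$ is \emph{null} if it is a zero of the principal symbol
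\[
\mathfrak g(\xi):=\xi_1\xi_2+\tfrac14\ep^2h^{-2}\xi(\cD)^2\,.
\]
The volume form is a constant multiple of $h\,\mathsf v$, with $\mathsf v:=i\,dz_1\wedge dz_2\wedge dt$. A divergence-free field $B$ thus defines the closed $2$-form
\[
\beta_B:=h\,i_B\mathsf v\,.
\]

We shall use the Cauchy--Kovalevskaya theorem for the curl operator, proved in~\cite{Annals} and stated in this form in~\cite[Appendix B]{ELP}: \emph{if $Y$ is an analytic field tangent to an embedded oriented analytic surface, and its dual $1$-form on the surface is closed, then~\eqref{ff} has an analytic solution near the surface that coincides with $Y$ on it.} We apply it to a narrow strip $\{x_2=0\}$ along $\gamma$, with $Y$ the surface gradient of $t$, and call the solution $B^{\rm s}$. It does not depend on $\ep$.

Fix a unit vector $v\in\RR^3$ that is nowhere tangent to $\gamma$, so that $E(t):=v\cdot n_1+i\,v\cdot n_2$ does not vanish. Fix also $\si>0$ with
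\begin{equation}\label{sigma}
(|\om|+1)\,\si\le\tfrac1{100}
\end{equation}
and so small that $\gamma$, $n_j$, $1/E$ and $B^{\rm s}$ are holomorphic near $\{z=0,\ |\im t|\le20\si\}$. We set
\[
\cU:=\{|z_1|,|z_2|<3,\ |\im t|<3\si\}\,.
\]

\subsection{Solutions with prescribed phase}

The next lemma is proved in Appendix~\ref{A.goursat}. Its point is the uniformity in $m$.

\begin{lemma}\label{L.goursat}
Given $C_0$, there are $\ep_0,C>0$ such that the following holds for $\ep\le\ep_0$ and all $m\ge1$. Let $G(z_1,t)$, $u_1$, $u_3$ be holomorphic for $|z_1|<20$, $|\im t|<20\si$, with
\[
z_1\pd_1G=mu_1G\,,\qquad \pd_tG=mu_3G\,,\qquad |u_1-1|\le\tfrac1{32}\,,\qquad |u_3|\le C_0\,.
\]
Then there is a holomorphic function $\phi$ on $\cU$, with $|\phi|\le C\ep$ and $\phi|_{z_2=0}=0$, such that $\Phi:=Ge^{m\phi}$ solves $\Delta\Phi+\la^2\Phi=0$. If $u_1,u_3$ depend holomorphically on parameters, so does $\phi$.
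\end{lemma}

As in~\cite{CK}, a solution of this Helmholtz equation yields the force-free field
\[
\cB[\Phi]:=\tfrac12\ep^3(\curl+\la)\curl(\Phi v)=\tfrac12\ep^3\big(\nabla(v\cdot\nabla\Phi)+\la\nabla\Phi\times v+\la^2\Phi v\big)\,.
\]
In coordinates,
\begin{equation}\label{cB}
\cB[\Phi]=(E\pd_1^2\Phi+E^*\pd_1\pd_2\Phi)\,\pd_2+(E\pd_1\pd_2\Phi+E^*\pd_2^2\Phi)\,\pd_1+\ep\,\mathcal Q\Phi\,.
\end{equation}
Here $\mathc$ is a second order operator with bounded holomorphic coefficients. Each of its terms contains at most one derivative other than $\cD$, so it lowers the order of vanishing at $z=0$ by at most one.

\subsection{The model field}

For small parameters $a>0$ and $\chi\ge0$, consider
\[
V:=\pd_t+i\om(z_1+\chi z_2+az_2^2)\,\pd_1-i\om(z_2+\chi z_1+az_1^2)\,\pd_2\,.
\]
The parameter $a$ creates the shear, and $\chi$ only serves to make $\iota_0$ irrational.

\begin{lemma}\label{L.base}
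There is a real force-free field $B^0$ with $B^0-V=O(\ep)$ in a fixed neighborhood of $\{|z_j|\le2,\ |\im t|\le2\si\}$. It is holomorphic in $\cU$. The $t$-component of $B^0-V$ is $O(|z|)$ and the other two are $O(|z|^2)$.
\end{lemma}

\begin{proof}
The coordinates $(x_1,t)$ are orthogonal on the strip, so $B^{\rm s}$ is parallel to $\pd_t$ there and equals $\gamma'$ on $\gamma$. The normal block of $\nabla B^{\rm s}$ on $\gamma$ is traceless because $\gamma'\cdot\gamma''=0$, and its antisymmetric part is a rotation of speed $\la/2$. The linearized transverse flow is therefore $\dot z_1=i\om z_1+q(t)z_2$. The points with $x_2=0$ are stationary, so $q=-i\om$. Hence $B^{\rm s}$ satisfies the conclusions of the lemma with $\chi=-1$ and $a=0$.

Now apply Lemma~\ref{L.goursat} to $G=z_1^m/(m(m-1)E)$ for $m=3,4$. By~\eqref{cB}, we get force-free fields $z_1^{m-2}\pd_2+O(\ep|z|^2)$. We multiply them by $-i\om(1+\chi)$ and $-i\om a$, respectively, and add them and their conjugates to $B^{\rm s}$.
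\end{proof}

Let $(w_1,w_2,t)$ be another set of coordinates, with the same involution, and put
\begin{gather*}
\psi:=w_1w_2\,,\qquad y:=b\psi\,,\qquad \iota:=\iota_0+y\,,\\
X:=\pd_t+i\iota\,(w_1\pd_{w_1}-w_2\pd_{w_2})\,,\qquad \beta_0:=i\,dw_1\wedge dw_2-\iota\,d\psi\wedge dt\,.
\end{gather*}
Thus $\beta_0$ is the contraction of $i\,dw_1\wedge dw_2\wedge dt$ with $X$.

\begin{lemma}\label{L.model}
There is a real local biholomorphism $k_\chi$ of $(\CC^2,0)$, analytic in $\chi$ and independent of $a$, with
\begin{equation}\label{k0}
k_0(w)=(w_1-\tfrac13w_2^2,\ w_2-\tfrac13w_1^2)+O(|w|^3)\,,
\end{equation}
such that $K_\chi(w,t):=(a^{-1}k_\chi(aw),t)$ satisfies $K_\chi^*V=X$ and $K_\chi^*(i_V\mathsf v)=\mu_\chi(\psi)\beta_0$. The constants are $\iota_0=\om\sqrt{1-\chi^2}$ and $b=a^2b_1(\chi)$, with $b_1(0)=-2\om/3$.
\end{lemma}

\begin{proof}
By scaling we may take $a=1$. The planar field $V-\pd_t$ is Hamiltonian, with first integral $z_1z_2+\frac\chi2(z_1^2+z_2^2)+\frac13(z_1^3+z_2^3)$. By the analytic Morse lemma with parameters, the frequency of its orbits is an analytic function of this integral and of $\chi$, equal to $\iota_0$ at the origin. Dividing by the frequency gives an analytic area-preserving circle action, which we linearize by averaging. In the linearizing coordinates, the frequency and the area density are functions of $\psi$.

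For $\chi=0$, insert $z_1=w_1+\cdots$ and $\dot w_1=i(\om+b_1\psi+\cdots)w_1$ in $\dot z_1=i\om(z_1+z_2^2)$. The quadratic terms give~\eqref{k0}, and the coefficient of $w_1^2w_2$ gives $b_1=-2\om/3$. Since $b_1\neq0$, a further change $w\mapsto f(\psi)w$ with $f(0)=1$ makes the frequency affine in $\psi$.
\end{proof}

For small $a$, the map $K_0$ is defined for $|w_j|<30$ and is $O(a)$-close to the identity there.

\section{Removing the islands: proof of Theorems~\ref{T.heal} and~\ref{T.main}}\label{S.proof}

We choose the parameters in the following order: $a$ small, a constant $H$ large, a threshold $\eta$ small, and then $\chi$, a radius $\rho$, and $\ep$. The constants in $O(a)$ depend only on the data fixed in Section~\ref{S.tubes}. The constants $C,c>0$ may also depend on $a$ and $H$, but not on the later parameters. The symbol $o(1)$ denotes a quantity that tends to zero with $\eta$, uniformly in everything chosen after $H$.

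\subsection{Null coordinates}\label{SS.null}

In the region where $\frac12<|w_1|<2$ and $y$ is small, we use the coordinates $(\te,t,y)$ with $w_1=e^{i\te}$. Then $X=\pd_t+\iota\,\pd_\te$.

Let $K$ be a holomorphic map, $C^1$-close to $K_0$ on an open subset of this region. At each point of its image there is a unique null covector $\xi=dz_1+\xi_2dz_2+\xi_3dt$, with $\xi_2$ small, that annihilates $K_*X$. Indeed, for $\ep=0$ it is given by $\xi_2=0$, and the implicit function theorem applies. As $K^*\xi$ annihilates $X$, it is proportional to
\[
d\te-\iota\,dt+s\,dy
\]
for some function $s$. The value of $s$ depends holomorphically on the point, on the $1$-jet of $K$ at it, and on $\ep,\chi$.

Consider the \emph{model case} $K=K_0$, $\ep=\chi=0$. Then $s=\pd_yz_1/\pd_\te z_1$. On $\{y=0\}$ this equals $s_1(aw_1)$, where, in terms of the first component of $k_0$,
\[
s_1(w):=\frac{\pd_{w_2}k_0^1(w,0)}{ib_1w^2\,\pd_{w_1}k_0^1(w,0)}\,.
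\]
By~\eqref{k0}, $s_1$ is holomorphic at $0$. This is the reason for our choice of model. With $s_*:=s_1(0)$, we have $s=s_*+O(a)$ on $\{y=0\}$.

For general $K$, we put $u:=s-s_*-iHy$ and define
\begin{equation}\label{Psi}
\Psi_K(\te,t,y):=(\te',t',y):=\big(\te+\iota u+s_*y+\tfrac i2Hy^2,\ t+u,\ y\big)\,.
\end{equation}
Since $d\iota=dy$, differentiation gives
\begin{equation}\label{null}
d\te'-\iota\,dt'=d\te-\iota\,dt+s\,dy\,,\qquad X=(Xt')\,(\pd_{t'}+\iota\,\pd_{\te'})\,.
\end{equation}
So the field lines are still straight in the new coordinates, and $d\te'-\iota\,dt'$ is null.

In the model case, $\Psi_{K_0}$ is $O(a)$-close to the identity on $\{y=0\}$. It therefore has an inverse $\Ga_0$ in a neighborhood of $\{y=0,\ 0\le\im\te\le\frac12,\ |\im t|\le\si\}$.

\subsection{Admissible domains}

For small $r>0$ we define the \emph{core} and the convex \emph{wedge}
\begin{align*}
C_r&:=\{|w_1|,|w_2|<\tfrac34+r,\ |\im t|<\si+r,\ |y|<r\}\,,\\
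\La_r&:=\{(\te,t,y):\ |y|<r,\ \im\te<\tfrac12+r,\ |\im t|+|\im y|<\si(r+\im\te)\}\,.
\end{align*}
The \emph{edge} of $\La_r$ is the set where $\im\te=-r$ and $t,y$ are real. For $k=(m,n)\in\ZZ^2$ with $m\ne0$, the mode $e^{i(m\te+nt)}$ is resonant at $y=\nu_k:=-\iota_0-n/m$. We set
\[
\cR_r:=\{k:\ m\ge1,\ |\nu_k|<r\}\,,
\]
and we always assume that
\begin{equation}\label{par}
\chi,\rho,\ep\le\eta\,,\qquad \iota_0\notin\mathbb Q\,,\qquad m\ge1/\eta\ \text{ on }\cR_{2\rho}\,,\qquad r\in[\rho,2\rho]\,.
\end{equation}
Once $\iota_0$ is irrational, the third condition holds for all small $\rho$.

\begin{definition}
A pair $(K,\Ga)$ of holomorphic maps is \emph{admissible of size $r$} if:
\begin{enumerate}
\item $\Ga$ is defined on $\La_r$, preserves $y$, and $\|\Ga-\Ga_0\|_{C^{10}}\le\eta$.
\item $K$ is real, is defined on
\[
D_r:=C_r\cup\Ga(\La_r)\cup\Ga(\La_r)^*\,,
\]
and satisfies $K(0,t)=(0,t)$ and $\|K-K_0\|_{C^{10}}\le\eta$.
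\item $\Psi_K\circ\Ga=\id$.
\end{enumerate}
\end{definition}

An admissible pair remains so if $r$ is decreased. We write $\|\cdot\|_r$ for the supremum norm on $D_r$.

\begin{lemma}\label{L.geom}
For an admissible pair, the following statements hold:
\begin{enumerate}
\item The two wedges $\Ga(\La_r)$ and $\Ga(\La_r)^*$ are disjoint.
\item $\Ga^{-1}(C_r)$ is connected and contains $\La_r^{\rm in}:=\La_r\cap\{\im\te>\frac25\}$.
\item $D_r$ is invariant under $(w,t)\mapsto(\tau w,t)$ for $0\le\tau\le1$.
\item The distance from $D_{r-\de}$ to the complement of $D_r$ is at least $c\de$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $y$, the $C^1$ distance from $\Ga$ to the identity is $O(a)+o(1)$. On $\Ga(\La_r)$ we thus have $|w_1|>\frac12$, $|w_2|=o(1)$ and $|\im t|<\si$. This proves (1), and shows that a point of $\Ga(\La_r)$ lies in $C_r$ exactly when $|w_1|<\frac34+r$. That inequality holds on the convex set $\La_r^{\rm in}$, and $|w_1|$ decreases when $\im\te$ grows in $\La_r$. This gives (2).

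In the coordinates of $\La_r$, the contracting radial flow has velocity $(i,0,-2y)$, up to errors $O(a)+o(1)$ in the first two components. It therefore increases $\im\te$ and $\si(r+\im\te)-|\im t|-|\im y|$. An orbit thus stays in the wedge until it enters the core, which is invariant. This proves (3). Finally, (4) holds for $C_r$ and $\La_r$, and it is preserved by $\Ga$, which has bounded $C^2$ norm and bounded inverse differential.
\end{proof}

The \emph{resonant fluxes} of a holomorphic $2$-form $\cE$ on $D_r$ are
\[
\cF_k(\cE):=\int e^{-i(m\te+nt)}\,\Ga^*\cE\,,\qquad k\in\cR_r\,,
\]
where the integral is over any torus $\{\im\te=\text{const},\ t\in\TT,\ y=\nu_k\}$ in $\La_r$. By Cauchy's theorem the choice does not matter. Letting the torus approach the edge, we get
\begin{equation}\label{decay}
|\cF_k(\cE)|\le Ce^{-mr}\|\cE\|_r\,.
\end{equation}
We say that a form has \emph{order $3$} if its pullback by $(w,t)\mapsto(\tau w,t)$ is $O(\tau^3)$.

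We can now state the two linear results. Both hold for suitable $a,H$ and all small $\eta$, for any admissible pair of size $r$, and for $0<\de\le r-\rho$.

\begin{proposition}\label{P.cohom}
Let $\mu(\psi)$ be real and holomorphic for $|y|<r$, with $|\mu-1|\le\frac12$. Let $\cE$ be a real, closed, bounded holomorphic $2$-form of order $3$ on $D_r$, with $\cF_k(\cE)=0$ for all $k\in\cR_r$. Then there are a real holomorphic function $\widehat\mu(\psi)$ and a real holomorphic field $U$ without $t$-component such that
\[
\mathcal L_U(\mu\beta_0)+\cE=\widehat\mu\,\beta_0\,,\qquad \|U\|_{r-\de}+\|\widehat\mu\|_{r-\de}\le C\de^{-4}\|\cE\|_r\,.
\]
Moreover, $U=\frac{\widehat\mu(0)}{2\mu(0)}(w_1\pd_{w_1}+w_2\pd_{w_2})+O(|w|^2)$.
\end{proposition}

\begin{proposition}\label{P.control}
Let $\cU_0:=\{|z_1|,|z_2|<\frac45,\ |\im t|<2\si\}$. For each sequence $\mathbf c=(c_k)\in\ell^1(\cR_r)$ there is a real force-free field $\widehat B$, holomorphic in $K(D_r)\cup\cU_0$, such that
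\begin{gather*}
\cF_k(K^*\beta_{\widehat B})=e^{-mr}c_k\quad\text{for all }k\in\cR_r\,,\\
\sup_{K(D_{r-\de})\cup\,\cU_0}|\widehat B|\le C\de^{-1}\|\mathbf c\|_{\ell^1}\,.
\end{gather*}
It vanishes on $\{z=0\}$ to order at least $1/(2\eta)$.
\end{proposition}

The essential fact is that the exponential factor here is the same as in~\eqref{decay}.

\subsection{The iterative step}

A \emph{state of size $r$} is a quadruple $(B,K,\Ga,\mu)$, where $(K,\Ga)$ is admissible of size $r$, the function $\mu$ is as in Proposition~\ref{P.cohom}, $B$ is a real force-free field holomorphic in $K(D_r)\cup\cU_0$, and the \emph{error}
\[
\cE:=K^*\beta_B-\mu\beta_0
\]
has order $3$. The error is a closed form.

\begin{lemma}\label{L.step}
Consider a state of size $r$ with $\mathsf e:=\|\cE\|_r\le c\de^{20}$, where $8\de\le r-\rho$. Then there is a quadruple $(B_+,K_+,\Ga_+,\mu_+)$ of size $r-8\de$, with error at most $C\de^{-16}\mathsf e^2$, such that
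\begin{equation}\label{incr}
\sup_{\cU_0}|B_+-B|+\|K_+-K\|_{C^{10}}+\|\Ga_+-\Ga\|_{C^{10}}+\sup|\mu_+-\mu|\le C\de^{-20}\mathsf e\,.
\end{equation}
It is a state, provided that these increments preserve the bounds required of $K,\Ga,\mu$. The field $B_+-B$ vanishes on the axis to order at least $1/(2\eta)$.
\end{lemma}

\begin{proof}
Write $r_j:=r-j\de$. By~\eqref{decay}, the sequence $c_k:=-e^{mr_1}\cF_k(\cE)$, $k\in\cR_{r_1}$, has $\ell^1$ norm at most $C\de^{-2}\mathsf e$. Proposition~\ref{P.control}, with size $r_1$, gives a field $\widehat B$. Set $B_+:=B+\widehat B$. The form $\widetilde\cE:=\cE+K^*\beta_{\widehat B}$ has order $3$, its resonant fluxes vanish on $\cR_{r_1}$, and $\|\widetilde\cE\|_{r_2}\le C\de^{-3}\mathsf e$. Proposition~\ref{P.cohom} then gives $U$ and $\widehat\mu$, bounded by $C\de^{-7}\mathsf e$ on $D_{r_3}$.

By Lemma~\ref{L.geom}(4), $K_+:=K\circ(\id+U)$ is defined on $D_{r_4}$. Taylor's formula and the Cauchy estimates give, on this set,
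\[
K_+^*\beta_{B_+}=(\id+U)^*(\mu\beta_0+\widetilde\cE)=(\mu+\widehat\mu)\beta_0+O(\de^{-16}\mathsf e^2)\,.
\]
The linear part of $\id+U$ is the dilation of $w$ by $1+c_0$, with $c_0:=\widehat\mu(0)/2\mu(0)$. The left hand side thus differs from $(1+c_0)^2\mu(0)\beta_0$ by a form of order $3$. With $\mu_+:=\mu+\widehat\mu+c_0^2\mu(0)$, the new error has order $3$ and the stated size.

It remains to update the wedge. As $\Psi_K$ depends only on the $1$-jet of $K$, the map $\Xi:=\Psi_{K_+}\circ\Ga$ is $C\de^{-8}\mathsf e$-close to the identity on $\La_{r_5}$. It preserves $y$, and by the contraction principle it has a holomorphic inverse on $\La_{r_6}$ with the same bound. Put $\Ga_+:=\Ga\circ\Xi^{-1}$. Then $\Psi_{K_+}\circ\Ga_+=\id$ and $\Ga_+(\La_{r_8})\subset\Ga(\La_{r_7})$, so the new domain is contained in $D_{r_7}$. The Cauchy estimates give~\eqref{incr}.
\end{proof}

\subsection{Conclusion of the proof}

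Fix $a$, $H$ and $\eta\le1/(2\ell)$ so that the previous results hold. Choose $\chi$ such that $\iota_0$ is irrational, and so small that $K_\chi$ and $\Ga:=\Psi_{K_\chi}^{-1}$ satisfy the admissibility bounds with $\eta/2$ for all small $\ep$. We may also assume that $|\mu_\chi-1|\le\frac14$. Then choose $\rho$ as in~\eqref{par}.

Let $B^0$ be the field of Lemma~\ref{L.base} and let $B'$ be as in Theorem~\ref{T.heal}. We take $\eta_*$ so small that the components of $B'-B^0$ are at most $\ep$. By Lemmas~\ref{L.base} and~\ref{L.model}, $(B',K_\chi,\Ga,\mu_\chi)$ is a state of size $2\rho$ with error $\mathsf e_0\le C\ep$.

We apply Lemma~\ref{L.step} repeatedly with $\de_j:=2^{-j}\rho/16$, so that the sizes decrease to $\rho$. The errors satisfy $\mathsf e_{j+1}\le C\de_j^{-16}\mathsf e_j^2$. If $\ep$ is small enough in terms of $\rho$, induction gives $\mathsf e_j\le2^{-21j}C\ep$. The increments~\eqref{incr} then add up to at most $C\rho^{-20}\ep$, so for small $\ep$ every quadruple is a state. The fields converge on $\cU_0$, and the maps $K$ and the functions $\mu$ converge on $C_\rho$. The limits satisfy
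\[
K^*\beta_B=\mu(\psi)\,\beta_0\qquad\text{on }C_\rho\,.
\]

We now restrict to the real solid torus $w_2=\bar w_1$, $\psi\le\rho/(2|b|)$, $t\in\TT$. There $K$ is real and $C^1$-close to the identity, so it is an analytic embedding, and it fixes the axis. Let $\overline\Om$ be its image. The kernels of $\beta_B$ and $\beta_0$ are spanned by $B$ and $X$, and $\mu>0$, so $K^*B$ is a positive multiple of $X$. Hence $B$ is integrable with shear in $\Om$.

The field $\widehat B:=B-B'$ is force-free in the tube $\mathcal T$ of radius $4\ep/5$. It vanishes to order $\ell$ on $\gamma$, and it is bounded by $C\rho^{-20}\ep$, while $B'$ has Euclidean length $1+O(\ep)$. This proves Theorem~\ref{T.heal}. The sign of $b$ is that of $-\om$, which we could prescribe. Moreover, $\Om$ lies within distance $2\ep(\rho/|b|)^{1/2}$ of $\gamma$, and $\rho$ can be taken as small as we wish. This proves Theorem~\ref{T.main}.

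\section{Solving the linearized problem via the cohomological equation}\label{S.cohom}

In this section we prove Proposition~\ref{P.cohom}. No Diophantine condition is needed, thanks to the following inequality. If $g$ is holomorphic in a closed disk of center $y$ and radius $\de$, then for any $\nu\in\CC$
\begin{equation}\label{division}
|g(y)|\le\de^{-1}\max_{|y'-y|=\de}|(y'-\nu)\,g(y')|\,.
\end{equation}
Indeed, $\log|g|$ is subharmonic and the mean of $\log|y'-\nu|$ on the circle is at least $\log\de$.

\subsection{Reduction to a scalar equation}

By Lemma~\ref{L.geom}(3), and since a $2$-form restricts to zero on the axis, the radial homotopy formula gives a real $1$-form $A$ of order $3$ with $dA=\cE$ and $\|A\|_r\le C\|\cE\|_r$. The function $f:=A(X)$ is $O(|w|^3)$. On the core we expand it as
\[
f=\sum_{m,n}f_{mn}(\psi)\,w^{[m]}e^{int}\,,
\]
where $w^{[m]}:=w_1^m$ for $m\ge0$ and $w^{[m]}:=w_2^{-m}$ for $m<0$. For $|y|<r$ we have
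\begin{equation}\label{coef}
|f_{mn}|\le\|f\|_r\,(\tfrac34+r)^{-|m|}e^{-(\si+r)|n|}\,.
\end{equation}

Let $k\in\cR_r$. On $\{y=\nu_k\}$ we have $m\iota+n=0$, so by~\eqref{Psi} the function $m\te+nt$ changes only by a constant under $\Ga$. We compute $\cF_k$ on a torus in $\La_r^{\rm in}$ and deform its image, within $C_r\cap\{y=\nu_k\}$, to a torus $\{|w_1|=\text{const},\ t\in\TT\}$. Up to a nonzero factor, we obtain
\begin{align*}
\int e^{-i(m\te+nt)}dA&=i\int e^{-i(m\te+nt)}(m\,d\te+n\,dt)\wedge A\\
&=im\int e^{-i(m\te+nt)}f\,d\te\wedge dt\,.
\end{align*}
Hence $f_{mn}$ vanishes at $y=\nu_k$. Since $f$ is real, so does $f_{-m,-n}$.

\subsection{The cohomological equation}

It follows that $F_{mn}:=f_{mn}/i(m\iota+n)$ is holomorphic in $|y|<r$ for every $(m,n)\ne0$. By~\eqref{division} and~\eqref{coef}, the series $F:=\sum F_{mn}w^{[m]}e^{int}$ converges in $C_r$ to a real solution of
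\begin{equation}\label{cohom}
XF=f-f_{00}\,,
\end{equation}
bounded by $C\de^{-3}\|f\|_r$ on $C_{r-\de}$. As $\iota_0$ is irrational, $F=O(|w|^3)$.

We now extend $F$ to the wedge. By~\eqref{null}, on $\La_r^{\rm in}$ the function $F':=F\circ\Ga$ satisfies
\[
(\pd_t+\iota\,\pd_\te)F'=f':=\frac{f-f_{00}}{Xt'}\circ\Ga\,.
\]
The right hand side is holomorphic in all of $\La_r$ and bounded by $C\|f\|_r$. The Fourier coefficients in $(\te,t)$ satisfy $i(m\iota+n)F_k'(y)=f_k'(y)$ for $|y|<r$. If $(\te,t,y)\in\La_{r-\de}$ and $|y'-y|\le c\de$, a shift of contour gives
\[
|f_k'(y')\,e^{i(m\te+nt)}|\le Ce^{-c\de|k|}\|f\|_r\,.
\]
The coefficient $F_0'$ is controlled by the estimate on the core. Using~\eqref{division} for the others, we see that the Fourier series of $F'$ converges in $\La_r$ and is bounded by $C\de^{-3}\|f\|_r$ on $\La_{r-\de}$. We extend $F$ to the other wedge by reality. By Lemma~\ref{L.geom}(1)--(2), the result is a single-valued solution of~\eqref{cohom} on $D_r$.

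\subsection{The vector field}

Let $\vartheta:=\frac i2(w_1dw_2-w_2dw_1)$, so that $\vartheta(X)=\iota\psi$. Since $f_{00}=O(\psi^2)$, the function $g:=(b\psi)^{-1}\pd_\psi f_{00}$ is holomorphic. The form
\[
A_0:=g\,\vartheta-(\iota\psi g-f_{00})\,dt
\]
satisfies $A_0(X)=f_{00}$ and $dA_0=\widehat\mu\,\beta_0$, with $\widehat\mu:=\pd_\psi(\psi g)$. Thus $\zeta:=A-dF-A_0$ annihilates $X$. As $X$ spans the kernel of $\beta_0$, there is a unique field $U$ without $t$-component such that $i_U(\mu\beta_0)=-\zeta$. Then
\[
\mathcal L_U(\mu\beta_0)=-d\zeta=\widehat\mu\,\beta_0-\cE\,.
\]
The bounds follow from the Cauchy estimates. Finally, $-\zeta$ equals $\widehat\mu(0)(\vartheta-\iota_0\psi\,dt)$ modulo a form of order $3$, which gives the linear part of $U$. This proves Proposition~\ref{P.cohom}.

\section{Control of the resonant fluxes by Gaussian beams}\label{S.control}

In this section we prove Proposition~\ref{P.control}. The variables $(\te,t,y)$ are now the coordinates of $\La_r$. We pull back all objects by $K\circ\Ga$, which extends as a $C^9$ map to $\overline{\La_r}$. In particular, $d\te-\iota\,dt$ is null.

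\subsection{The model phase}

In the model case, the null coordinates on $\{w_2=0\}$ can be written in terms of $(z_1,t)$. Let $w_1(z_1)$ be the inverse of $w_1\mapsto a^{-1}k_0^1(aw_1,0)$, put $u_0:=s_1(aw_1(z_1))-s_*$, and define
\[
W:=e^{i\Theta}:=w_1(z_1)\,e^{i\om u_0}\,,\qquad Z:=t+u_0\,.
\]
The functions $W=z_1(1+O(a))$ and $Z=t+O(a)$ are holomorphic for $|z_1|<25$.

\begin{lemma}\label{L.phase}
After composition with $K_0\circ\Ga_0$,
\begin{gather*}
\Theta=\te+c_1y+O(y^2)\,,\qquad Z=t+c_2y+O(y^2)\,,\\
i(\Theta-\om Z)=i(\te-\om t)-(\tfrac12H+c_3)y^2+O(y^3)\,.
\end{gather*}
The coefficients are functions of $\te$ with $|c_1|+|c_2|\le C_aH$ and $|c_3|\le C_a$, where $C_a$ does not depend on $H\ge1$.
\end{lemma}

\begin{proof}
Let $(\te^\circ,t^\circ,y)$ be the model coordinates~\eqref{Psi} with $H=0$. By construction $(\Theta,Z)=(\te^\circ,t^\circ)$ on $\{y=0\}$, so $d(\Theta-\om Z)$ annihilates $X$ there. This covector has no $dz_2$ component. It is therefore proportional to the null covector $d\te^\circ-\om\,dt^\circ$, and $\Theta-\om Z=\te^\circ-\om t^\circ+O(y^2)$. It only remains to substitute $t^\circ=t+iHy$ and $\te^\circ=\te+i\om Hy+\frac i2Hy^2$.
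\end{proof}

\subsection{The beams}

Set $\vk:=H^{-2}$. Fix $k=(m,n)\in\cR_r$, and write $\nu:=\nu_k$ and $l:=\lfloor\vk m\rfloor$. For $p\in\TT^2$ and small $q\in\CC^2$, let
\[
G:=W^{m-l}e^{inZ}\exp\big\{(l+mq_1)We^{-ip_1}+l\cos(Z-p_2)+mq_2\sin(Z-p_2)\big\}\,.
\]
Lemma~\ref{L.goursat} applies, also for $|\im p|\le1$, because $u_1=1+O(a+\vk+|q|)$ and $u_3$ is bounded. Let $\Phi=Ge^{m\phi}$ be the resulting solution, and put $\cS:=m^{-1}\log\Phi$ on the universal cover of $\overline{\La_r}$.

By~\eqref{par}, we have $n/m=-\om+o(1)$, $l/m=\vk+o(1)$ and $\phi=o(1)$. Hence $\cS=\cS_0+o(1)$ in $C^9$, jointly in $(\te,t,y,p,q)$ on bounded sets, where
\[
\cS_0:=i(\Theta-\om Z)+\vk\big(e^{i(\Theta-p_1)}-i\Theta+\cos(Z-p_2)\big)+q_1e^{i(\Theta-p_1)}+q_2\sin(Z-p_2)
\]
and $\Theta,Z$ are as in Lemma~\ref{L.phase}.

We want the beam to peak at the point $x_p:=(p_1-ir,p_2,\nu)$ of the edge. At $(p,0)$ we have $(\pd_\te\cS_0,\pd_t\cS_0)=(i+iq_1,-i\om+q_2)$, and $\pd_y\cS_0=0$ if $q=0$. By the implicit function theorem there is a periodic function $q=q(p)$, which is $o(1)$ in $C^8$, such that
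\[
d\cS(x_p)=i\big(d\te+\tfrac nm\,dt\big)+\varsigma\,dy\,,\qquad \varsigma(p)=o(1)\,.
\]
We fix this $q$ from now on.

The next step is where the null coordinates are used. The covector $\xi:=d\te+\frac nm\,dt$ equals $d\te-\iota\,dt$ at $x_p$, so it is null. On the other hand, the Helmholtz equation says that $m\,\mathfrak g(d\cS)$ is bounded, together with its derivatives. Therefore, denoting also by $\mathfrak g$ the associated bilinear form,
\[
\varsigma\,\big(2i\,\mathfrak g(\xi,dy)+\varsigma\,\mathfrak g(dy)\big)=O(1/m)\,.
\]
In the model case $\xi$ is a multiple of $dz_1$ and $\pd y/\pd z_2=b(w_1+O(a))\ne0$. Thus $|\mathfrak g(\xi,dy)|\ge c$, and we conclude that
\begin{equation}\label{varsigma}
\|\varsigma\|_{C^3(\TT^2)}\le C/m\,.
\end{equation}

For $\mathbf v=(v_1,v_2)\in[-\pi,\pi]^2$ and $y\in[-r,r]$, define
\begin{gather*}
Q(p,\mathbf v,y):=\cS(p_1+v_1-ir,\,p_2+v_2,\,y)-\cS(x_p)-\tfrac im\,k\cdot\mathbf v-\varsigma\,(y-\nu)\,,\\
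\mathsf d^2:=|\mathbf v|^2+(y-\nu)^2\,.
\end{gather*}

\begin{lemma}\label{L.peak}
If $H$ is large and $\eta$ is small, then for $|\alpha|\le3$
\[
\re Q\le-c\,\mathsf d^2\,,\qquad |\pd_p^\alpha Q|\le C\mathsf d^2\,,\qquad |\pd_yQ|\le C\mathsf d\,.
\]
\end{lemma}

\begin{proof}
For every $p$, the function $Q$ vanishes to second order at $(\mathbf v,y)=(0,\nu)$. This gives the last two bounds. By Lemma~\ref{L.phase}, its quadratic part is, up to an error $o(1)\mathsf d^2$,
\[
-(\tfrac12H+c_3)(y-\nu)^2-\frac\vk2\sum_{j=1}^2\big(v_j+c_j(y-\nu)\big)^2\,.
\]
For real $x,x'$ we have $\re(x+c_jx')^2\ge\frac12x^2-|c_j|^2x'^2$. Moreover, $\vk|c_j|^2\le C_a^2$. The real part of the quadratic form is thus at most $-\frac H4(y-\nu)^2-\frac\vk4|\mathbf v|^2$ if $H$ is large. This proves the first bound for $|\mathbf v|$ smaller than a constant independent of $\eta$. For the remaining $\mathbf v$, it follows from $\re Q=\vk(\cos v_1+\cos v_2-2)+o(1)$.
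\end{proof}

We define the force-free beam
\[
B_{k,p}:=\frac{\cB[\Phi]}{m\,\Phi(x_p)}\,.
\]
It is holomorphic in $\cU$ and vanishes on the axis to order $m-l-2\ge m/2$.

\begin{lemma}\label{L.size}
We have $|B_{k,p}|\le Cm\,e^{-m\de/3}$ on $K(\Ga(\La_{r-\de}))$. On the set
\[
\cU_1:=\{|z_1|\le\tfrac45,\ |z_2|\le2,\ |\im t|\le2\si\}\,,
\]
which contains $\cU_0$, $K(C_r)$ and $K(\Ga(\La_r)^*)$, we have $\|B_{k,p}\|_{C^3}\le Ce^{-m/10}$.
\end{lemma}

\begin{proof}
On $\{y=0\}$, with $q=0$, the derivatives of $\cS_0$ in $\te$, $t$ and $y$ are $i+O(\vk)$, $-i\om+O(\vk)$ and $O(C_a\vk H)$. For large $H$ and small $\eta$ we infer that
\[
|\pd_\te\cS-i|\le\tfrac12\,,\qquad |\pd_t\cS|,|\pd_y\cS|\le|\om|+1\qquad\text{on }\overline{\La_r}\,.
\]
Join $x=(\te,t,y)\in\La_{r-\de}$ by a segment to the point $x':=(\re\te-ir,\re t,\re y)$ of the edge. By~\eqref{sigma},
\[
\re\cS(x)-\re\cS(x')\le\big(-\tfrac12+(|\om|+1)\si\big)(r+\im\te)\le-\de/3\,.
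\]
By Lemma~\ref{L.peak} and~\eqref{varsigma}, $|\Phi(x')|\le C|\Phi(x_p)|$. As $|\cB[\Phi]|\le Cm^2|\Phi|$ on the wedge, the first bound follows.

In a fixed small neighborhood of $\cU_1$, the formula for $G$ gives
\[
m^{-1}\log|\Phi/\Phi(x_p)|\le\log0.81+3\si(|\om|+1)+O(a+\vk)+o(1)\le-\tfrac1{10}\,.
\]
The Cauchy estimates then give the second bound.
\end{proof}

\subsection{The resonant fluxes of the beams}

By~\eqref{cB}, $\cB[\Phi]=m^2\Phi\,\big(E(\pd_1\cS)^2\pd_2+o(1)\big)$ on the wedge. Consider the torus of the edge at height $y$, parametrized by $(\te,t)=(p_1+v_1-ir,p_2+v_2)$. The restriction of $\beta_{B_{k,p}}$ to it has the form
\[
m\,e^{ik\cdot\mathbf v}\,e^{mQ(p,\mathbf v,y)}J(p,\mathbf v,y)\,dv_1\wedge dv_2\,.
\]
The amplitude $J$ includes the factor $e^{m\varsigma(y-\nu)}$, and it is bounded in $C^3$ by~\eqref{varsigma}. Since $E$, $\pd_1\cS$ and $\pd y/\pd z_2$ are bounded away from zero at $x_p$, we have $|J(p,0,\nu)|\ge c$.

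For $k'=(m',n')\in\cR_r$, we can compute the flux on the edge:
\begin{gather*}
e^{m'r}\cF_{k'}(K^*\beta_{B_{k,p}})=e^{-ik'\cdot p}N_{k'k}(p)\,,\\
N_{k'k}(p):=m\int_{[-\pi,\pi]^2}e^{i(k-k')\cdot\mathbf v}\,e^{mQ(p,\mathbf v,\nu_{k'})}J(p,\mathbf v,\nu_{k'})\,d\mathbf v\,.
\end{gather*}

\begin{lemma}\label{L.N}
The periodic functions $N_{k'k}$ satisfy
\[
\|N_{k'k}\|_{C^3(\TT^2)}\le C\,,\qquad |N_{kk}|\ge c\,,\qquad |N_{k'k}-N_{kk}|\le Cm^{-1/2}|k-k'|\,.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{L.peak}, $|\pd_p^\alpha(e^{mQ}J)|\le C(1+m\mathsf d^2)^3e^{-cm\mathsf d^2}$ for $|\alpha|\le3$. This gives the first bound. Rescaling $\mathbf v$ by $m^{-1/2}$, we find
\[
|N_{kk}|=\frac{2\pi\,|J(p,0,\nu)|}{|\det\pd_{\mathbf v}^2Q(p,0,\nu)|^{1/2}}+O(m^{-1/2})\,,
\]
which gives the second because $m\ge1/\eta$. For the third, we use
\[
|e^{i(k-k')\cdot\mathbf v}-1|\le|k-k'||\mathbf v|\,,\qquad |\pd_y(e^{mQ}J)|\le C(1+m\mathsf d)\,e^{-cm\mathsf d^2}\,,
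\]
together with
\[
|\nu_{k'}-\nu_k|=m^{-1}\big|n-n'-\tfrac{n'}{m'}(m-m')\big|\le Cm^{-1}|k-k'|\,.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{P.control}}

We superpose the beams along the resonant torus:
\[
B_k:=\frac1{4\pi^2}\int_{\TT^2}\frac{e^{ik\cdot p}}{N_{kk}(p)}\,B_{k,p}\,dp\,.
\]
These force-free fields satisfy the bounds of Lemma~\ref{L.size}. Their normalized fluxes are
\[
M_{k'k}:=e^{m'r}\cF_{k'}(K^*\beta_{B_k})=\frac1{4\pi^2}\int_{\TT^2}e^{i(k-k')\cdot p}\,\frac{N_{k'k}(p)}{N_{kk}(p)}\,dp\,.
\]
Clearly $M_{kk}=1$. For $k'\ne k$ we can either integrate by parts three times or subtract $1$ from the quotient. By Lemma~\ref{L.N},
\[
|M_{k'k}|\le C\min\big\{|k-k'|^{-3},\ m^{-1/2}|k-k'|\big\}\,.
\]
Splitting the sum at $|k-k'|=m^{1/8}$, we get $\sum_{k'\ne k}|M_{k'k}|\le Cm^{-1/8}$.

Let $M'_{k'k}$ be the normalized fluxes of the conjugate field $B_k^*$. By Lemma~\ref{L.size}, this field is $O(e^{-m/10})$ in $C^3$ on $K(\Ga(\La_r))$. Hence $|M'_{k'k}|\le Ce^{-m/10}|k'|^{-3}$.

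Since $m\ge1/\eta$, the real-linear operator $\mathbf x\mapsto M\mathbf x+M'\bar{\mathbf x}$ on $\ell^1(\cR_r)$ is within $C\eta^{1/8}$ of the identity. For small $\eta$ it is invertible, and $M\mathbf x+M'\bar{\mathbf x}=\mathbf c$ has a solution with $\|\mathbf x\|_{\ell^1}\le2\|\mathbf c\|_{\ell^1}$. We set
\[
\widehat B:=\sum_{k\in\cR_r}\big(x_kB_k+\bar x_kB_k^*\big)\,.
\]
By Lemma~\ref{L.size}, the series converges locally uniformly in $K(D_r)\cup\cU_0$ and satisfies the required bound. Its fluxes can be computed term by term on tori inside $\La_r$. Each term vanishes on the axis to order at least $m/2\ge1/(2\eta)$. This completes the proof.

\appendix

\section{A Goursat problem with a large parameter}\label{A.goursat}

We prove Lemma~\ref{L.goursat} by the method of majorants, in a Banach algebra of the kind used by Wagschal~\cite{Wag}. Write $\pd_3:=\pd_t$ and $R:=(10,10,10\si)$. Let $\mathbb A$ be the space of holomorphic germs along $\{0\}\times\TT$ with finite norm
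\[
\|f\|:=\sum_{\alpha\in\mathbb N^3}\frac{R^\alpha}{|\alpha|!}\,\sup_{t\in\TT}|\pd^\alpha f(0,0,t)|\,.
\]
It is a Banach algebra because $\binom\alpha\beta\le\binom{|\alpha|}{|\beta|}$. By Taylor's formula and the multinomial theorem, its elements are holomorphic in $\cU$, with $\sup_{\cU}|f|\le\|f\|$. Conversely, the Cauchy estimates give $\|f\|\le8\sup|f|$, where the supremum is over $|z_j|<20$, $|\im t|<20\si$. The norms of the first derivatives of $f$ are bounded by a multiple of the same supremum. In particular, $\|u_1-1\|\le\frac14$.

Given $f\in\mathbb A$, define $\phi$ by
\[
(1+m^{-1}z_1\pd_1)\,\pd_2\phi=f\,,\qquad \phi|_{z_2=0}=0\,.
\]
On the axis this means $\pd^\alpha\pd_2\phi=(1+\alpha_1/m)^{-1}\pd^\alpha f$. Thus $\|\pd_2\phi\|\le\|f\|$ and $\|\phi\|\le10\|f\|$. We claim that, uniformly in $m$,
\begin{equation}\label{maj}
\|\pd_i\phi\|+\|m^{-1}z_1\pd_i\pd_j\phi\|\le C\|f\|\,,\qquad i,j\in\{1,2,3\}\,.
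\end{equation}
Let $\mathbf e_i$ be the unit multi-indices. On the axis, $\pd^\alpha\pd_i\phi$ is either zero or bounded by $|\pd^\beta f|$, with $\beta=\alpha+\mathbf e_i-\mathbf e_2$. Likewise, $\pd^\alpha(m^{-1}z_1\pd_i\pd_j\phi)$ is either zero or equal to
\[
\frac{\alpha_1}{m+\beta_1}\,\pd^\beta f\,,\qquad \beta=\alpha+\mathbf e_i+\mathbf e_j-\mathbf e_1-\mathbf e_2\,.
\]
The factor is at most $1$, since $\beta_1\ge\alpha_1-1$. In both cases $|\beta|=|\alpha|$, so~\eqref{maj} follows.

Now insert $\Phi=Ge^{m\phi}$ in $\frac14\ep^2(\Delta+\la^2)\Phi=0$ and multiply by $z_1/(m^2\Phi)$. Put
\[
\Pi:=\frac{\cD\Phi}{m\Phi}=u_3-i\varpi u_1+\cD\phi\,.
\]
By~\eqref{lap}, the equation becomes
\begin{align*}
f={}&-(u_1-1+z_1\pd_1\phi)\,\pd_2\phi-\frac{z_1\pd_1h\,\pd_2\phi+\pd_2h\,(u_1+z_1\pd_1\phi)}{2mh}\\
&-\frac{\ep^2z_1}4\bigg(\frac{\Pi^2}{h^2}+\frac{\cD(h^{-1}\Pi)}{mh}+\frac{\la^2}{m^2}\bigg)\,.
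\end{align*}
We have $\pd_1h,\pd_2h=O(\ep)$, and second derivatives of $\phi$ appear only in the combinations controlled by~\eqref{maj}. As a function of $f$, the right hand side therefore has norm $O(\ep)$ at $f=0$. Its Lipschitz constant on the ball of radius $\tau\le1$ is at most $\frac14+C(\tau+\ep)$. So it is a contraction of a ball of radius $C\ep$, uniformly in $m$. The fixed point gives $\phi$, and it depends holomorphically on $u_1$ and $u_3$. \qed

\end{document}
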